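\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{coroD}{Corollary D}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Boundary representations without symmetry]{Equidistribution and irreducibility of boundary representations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
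We prove that the quasi-regular representation on the Poisson boundary is irreducible for every generating random walk of finite entropy on a countable acylindrically hyperbolic group. We also prove irreducibility for every Patterson density of divergence type of a non-elementary discrete group in pinched negative curvature. No symmetry, mixing or moment condition is assumed. For convex cocompact groups we deduce an equidistribution theorem for operator-valued measures, valid for all H\"older potentials. Its weights differ from those used by Boyer and Mayeda for symmetric potentials, and we show that their weights fail for every non-reversible potential.
\end{abstract}

\maketitle

\section{Introduction}

A group which preserves a measure class acts unitarily on the corresponding $L^2$ space. Ergodicity is necessary for this \emph{quasi-regular representation} to be irreducible, but it is far from sufficient. The model case in which irreducibility holds is that of a lattice of $PSL(2,\mathbb R)$ acting on the circle \cite{CS}. Bader and Muchnik \cite{BM} proposed that the explanation lies in random walks. For Poisson boundaries of countable groups, their conjecture reads as follows. A probability measure on a group is \emph{generating} if its support generates the group as a semigroup.

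\begin{conjecture}
If $\mu$ is a generating probability measure on $\Gamma$, then the quasi-regular representation of $\Gamma$ on the Poisson boundary of $\mu$ is irreducible.
\end{conjecture}

Bj\"orklund, Hartman and Oppelmayer \cite{BHO} found solvable counterexamples, so some hypothesis is needed. In negative curvature, irreducibility is known for Patterson--Sullivan measures of compact manifolds \cite{BM}, of certain CAT($-1$) quotients with finite Bowen--Margulis measure \cite{Boy}, and of hyperbolic groups \cite{Ga,Gl}. Garncarek's theorem \cite{Ga} covers the harmonic measures of symmetric walks with an exponential moment which satisfy Ancona's inequality. Ma \cite{Ma} treated the Thurston measure class for mapping class groups. Boyer and Mayeda \cite{BoMa} proved an equidistribution theorem, and deduced irreducibility, for Patterson densities of convex cocompact groups, under the assumptions that the potential is symmetric and the Gibbs measure is mixing. Boyer and Garncarek \cite{BG} obtained, for hyperbolic groups, the stronger property that Kuhn and Steger \cite{KS} call monotony.

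All these results in negative curvature rest on a symmetry between $\gamma$ and $\gamma^{-1}$ and on estimates of the Harish-Chandra function. On free groups, Kuhn, Saliani and Steger \cite{KSS2,KSS3} handle non-symmetric examples built from finite systems of matrices. To our knowledge the conjecture was open even for a general finitely supported walk on a surface group.

We reverse the order of the argument of \cite{BM,BoMa}. We first prove irreducibility, using only recurrence on the space of geodesics, and then deduce equidistribution.

\subsection*{Notation}
Let $\Gamma$ be a countable group with a non-elementary isometric action on a separable geodesic Gromov hyperbolic space $X$. Fix $o\in X$ and put $|g|=d(o,go)$. A quasi-invariant probability measure $\nu$ on $\partial X$ defines the representation and the Harish-Chandra function
\[
\pi_\nu(g)u=\Big(\frac{dg\nu}{d\nu}\Big)^{1/2}u\circ g^{-1}\quad(u\in L^2(\nu)),\qquad \phi(g)=\langle\pi_\nu(g)\one,\one\rangle .
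\]
We write $\pi$ for $\pi_\nu$, and we identify a bounded function with its multiplication operator.

A \emph{covariant pair} $(\rho,E)$ consists of a unitary representation $\rho$ of $\Gamma$ and a projection-valued measure $E$ on $\partial X$, on the same Hilbert space, with $\rho(g)E(U)\rho(g)^{-1}=E(gU)$. A bounded intertwiner $T$ from $\pi_\nu$ to $\rho$ is \emph{local} if $T\one_U=E(U)T$ for all Borel sets $U$. We call $\nu$ \emph{rigid} if every bounded intertwiner from $\pi_\nu$ to every covariant pair is local. This is a form of monotony.

In the \emph{Riemannian setting}, $X$ is a complete simply connected manifold with pinched curvature at most $-1$, the group $\Gamma$ is discrete, and $F:T^1X\to\mathbb R$ is a $\Gamma$-invariant H\"older potential with finite critical exponent $\sigma$. Put
\[
p(g)=\exp\int_o^{go}(F-\sigma),\qquad \check p(g)=p(g^{-1}).
\]
The pair $(\Gamma,F)$ is of \emph{divergence type} if $\sum_gp(g)=\infty$. This holds whenever the Gibbs measure is finite, in particular when $\Gamma$ is convex cocompact. The Patterson density of dimension $\sigma$ is then unique up to a scalar. We denote by $\nu^F$ its value at $o$, normalized to have mass one. We call $F$ \emph{reversible} if its integral along each closed geodesic is the same in both directions.

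\subsection*{The operator-valued measures}
Let $\Gamma$ be convex cocompact, $\nu=\nu^F$, and $f\in C(\overline X)$. Up to a positive normalizing constant, the averages of \cite{BoMa} are
\[
\mathcal M^n(f)=e^{-\sigma n}\sum_{n-1\le|\gamma|<n}e^{\int_o^{\gamma o}F}f(\gamma o)\frac{\pi(\gamma)}{\phi(\gamma)} .
\]
We take the weights from the representation itself:
\[
\mathcal N^n(f)=\frac1{\Phi_n}\sum_{|\gamma|\le n}\phi(\gamma)^2f(\gamma o)\frac{\pi(\gamma)}{\phi(\gamma)},\qquad \Phi_n=\sum_{|\gamma|\le n}\phi(\gamma)^2 .
\]
For symmetric $F$, the function $\phi(\gamma)^2$ is comparable to $(1+|\gamma|)^2p(\gamma)$. In that case the two families of weights are comparable on each annulus, after normalization.

\subsection*{Main results}

\begin{theoremA}[Equidistribution]
In the Riemannian setting, let $\Gamma$ be convex cocompact and let $F$ be any H\"older potential. Then $\sup_n\|\mathcal N^n\|<\infty$, and for all $f\in C(\overline X)$ and $u,v\in L^2(\nu^F)$,
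\[
\lim_{n\to\infty}\langle\mathcal N^n(f)u,v\rangle=\int u\,d\nu^F\int f\,\overline v\,d\nu^F .
\]
If $F$ is not reversible, then $\sup_n\|\mathcal M^n(\one)\|=\infty$, so $\mathcal M^n$ has no weak* limit.
\end{theoremA}

Thus both hypotheses of \cite[Theorem A]{BoMa}, symmetry and mixing, can be removed after a change of weights, and some change is necessary. Taking $f=\one$ gives an ergodic theorem: $\mathcal N^n(\one)$ converges weakly to the projection onto the constants.

For irreducibility we can also remove convex cocompactness and the finiteness of the Gibbs measure.

\begin{theoremB}[Patterson densities]
In the Riemannian setting, if $(\Gamma,F)$ is of divergence type, then $\nu^F$ is rigid and $\pi_{\nu^F}$ is irreducible.
\end{theoremB}

A loxodromic element $b$ is \emph{WPD} if for every $r$ there is $L$ such that only finitely many $g\in\Gamma$ move both $o$ and $b^Lo$ by at most $r$.

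\begin{theoremC}[Random walks]
Suppose that $\Gamma$ contains a loxodromic WPD element for its action on $X$. Let $\mu$ be a generating probability measure with finite entropy $H(\mu)=-\sum\mu(g)\log\mu(g)$, and let $\nu$ be its harmonic measure on $\partial X$. Then $\nu$ is rigid and $\pi_\nu$ is irreducible.

In particular, the Conjecture holds for all generating measures of finite entropy on all countable acylindrically hyperbolic groups.
\end{theoremC}

This applies to non-elementary hyperbolic and relatively hyperbolic groups, to mapping class groups of closed hyperbolic surfaces, and to $\mathrm{Out}(\mathbb F_n)$ for $n\ge2$.

\begin{coroD}[Classification and monotony]
Let $\nu$ be as in Theorem B or Theorem C.
\begin{enumerate}
\item For any quasi-invariant probability measure $\nu'$ on $\partial X$, the representations $\pi_\nu$ and $\pi_{\nu'}$ are equivalent if and only if the measures $\nu$ and $\nu'$ are equivalent.
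\item If $\partial X$ is compact, then multiplication is the only $\Gamma$-equivariant positive unital linear map $C(\partial X)\to\mathcal B(L^2(\nu))$.
\end{enumerate}
\end{coroD}

Divergence cannot be replaced by ergodicity in Theorem B; see Remark \ref{sharp}. We do not know whether Theorem C holds for infinite entropy. In that range $\partial X$ need not be the Poisson boundary \cite{CF}, and our proof uses finite entropy in an essential way.

The proof of rigidity has two steps. In both settings there is an invariant measure $k^2\,\check\nu\otimes\nu$ on pairs of boundary points, and $k$ is an analogue of the Knapp--Stein kernel.
\begin{itemize}
\item \textbf{Step 1:} By recurrence, an intertwiner which is not local dominates, off the diagonal, the integral operator $K$ with kernel $k$.
\item \textbf{Step 2:} Since $k$ is positive, $K$ is then bounded, and this contradicts ergodicity.
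\end{itemize}
Off-diagonal blocks of intertwiners also appear, under a Hilbert--Schmidt hypothesis, in the work of Hebisch, Kuhn and Steger on free groups \cite{HKS}.

\subsection*{Structure of the paper}
Section \ref{prelim} collects the geometry and the results that we quote. Sections \ref{HC} and \ref{UB} concern convex cocompact groups and are needed only for Theorem A. Section \ref{inter} proves a criterion for rigidity, and Section \ref{rec} verifies it for Patterson densities and for random walks. Section \ref{concl} contains the proofs of the main results.

\section{Preliminaries}\label{prelim}

\subsection{Hyperbolic geometry}
Let $\delta$ be the hyperbolicity constant of $X$, and give $Z=\partial X$ a visual metric based at $o$. It is a Polish space. Write $(\cdot|\cdot)_x$ for the Gromov product and put $\beta_\xi(x,y)=2(\xi|y)_x-d(x,y)$. Up to errors $O(\delta)$, the function $\beta_\xi$ is a cocycle and
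\begin{equation}\label{change}
(\zeta|\xi)_x-(\zeta|\xi)_y=\tfrac12\big(\beta_\zeta(x,y)+\beta_\xi(x,y)\big).
\end{equation}

\begin{lemma}\label{geom}
Suppose that $(\zeta|\xi)_x\le R$ and $(\zeta|\xi)_y\le R$. Then
\begin{enumerate}
\item $d(x,y)\le|\beta_\xi(x,y)|+4R+O(\delta)$;
\item $(\omega|\xi)_x+(\omega|\zeta)_y\ge\beta_\xi(x,y)-R-O(\delta)$ for all $\omega\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the errors $O(\delta)$ and the argument $(x,y)$. By \eqref{change}, $|\beta_\zeta+\beta_\xi|\le2R$. One of $(\xi|y)_x$ and $(\zeta|y)_x$ is at most $R$, so one of $\beta_\xi,\beta_\zeta$ is at most $2R-d(x,y)$. This gives (1). By \eqref{change} again, $(\omega|\xi)_x\ge\frac12(\beta_\omega+\beta_\xi)$ and $(\omega|\zeta)_y\ge-\frac12(\beta_\omega+\beta_\zeta)$. Adding these gives (2).
\end{proof}

A \emph{box} is a pair $(A,B)$ of open subsets of $Z$ at positive distance from each other. Given a box, put
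\begin{align*}
S&=\{g: g(Z\setminus A)\subset B\}=\{g:g^{-1}(Z\setminus B)\subset A\},\\
S_\eps&=\{g\in S:\ \diam g(Z\setminus A)\le\eps,\ \diam g^{-1}(Z\setminus B)\le\eps\}.
\end{align*}
For $g\in S$ we have $gB\subset B$ and $g^{-1}A\subset A$, and hence
\begin{equation}\label{cross}
A\times gB=(A\times B)\cap g(A\times B).
\end{equation}
For $g\in S_\eps$ the sets $gB$ and $g^{-1}A$ have diameter at most $\eps$. The definitions are unchanged when $(g,A,B)$ is replaced by $(g^{-1},B,A)$. We call this symmetry \emph{reflection}.

\begin{lemma}\label{contract}
For every compact $D\subset A\times B$ and every $\eps>0$ there is $t$ such that the conditions $(\zeta,\xi)\in D\cap gD$ and $\beta_\xi(o,go)\ge t$ imply $g\in S_\eps$.
\end{lemma}

\begin{proof}
Choose $\eta<\eps/2$ such that the $\eta$-neighbourhoods of the projections of $D$ lie in $A$ and $B$. If $t$ is large, Lemma \ref{geom}(2) shows that for each $\omega$, either $\omega$ is $\eta$-close to $\xi$ or $g^{-1}\omega$ is $\eta$-close to $g^{-1}\zeta$. So $g(Z\setminus A)$ lies in the $\eta$-ball about $\xi$, and $g^{-1}(Z\setminus B)$ lies in the $\eta$-ball about $g^{-1}\zeta$.
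\end{proof}

\begin{lemma}\label{chains}
Let $b$ be a loxodromic WPD element. There is a box with $b^-\in A$ and $b^+\in B$ which has the following property, as does its reflection. Let $0<\eta\le d(A,B)/3$, and let $\widehat B$ be the $\eta$-neighbourhood of $B$. There is $J$ such that, for each $\xi$, every finite subset of $\{g\in S:\xi\in gB\}$ splits into $J$ sequences in which
\[
\diam(g^{-1}g'\widehat B)<\eta\quad\text{whenever $g$ precedes $g'$.}
\]
\end{lemma}

\begin{proof}
Put $y=b^Lo$. Since $(b^-|b^+)_y=(b^-|b^+)_o$, there is $R$, independent of $L$, such that all points $(\zeta,\xi)$ of a small enough box about $(b^-,b^+)$ satisfy
\[
(\zeta|\xi)_o\le R,\qquad(\zeta|\xi)_y\le R,\qquad|\beta_\xi(o,y)-\beta_{b^+}(o,y)|\le R .
\]
Fix $(\zeta,\xi)$ and consider the elements $g$ with $(\zeta,\xi)\in g(A\times B)$. Call $\beta_\xi(o,go)$ the height of $g$. If two heights differ by at most $1$, then $|\beta_\xi(gy,g'y)|\le 2R+1+O(\delta)$. Lemma \ref{geom}(1) then bounds $d(go,g'o)$ and $d(gy,g'y)$ by a number $r$ independent of $L$. Choose $L$ for this $r$ by the WPD property. The number of elements with height in any unit interval is then uniformly bounded.

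Now let $\xi\in B$ and pick any $\zeta\in A$. By \eqref{cross}, this bound applies to the elements $g\in S$ with $\xi\in gB$. List the given finite set by increasing height, and split the list into residue classes modulo $J$. If $g$ precedes $g'$ in a class and $\omega\in\widehat B$, then Lemma \ref{geom}(2) gives
\[
(g^{-1}g'\omega|g^{-1}\xi)_o+(\omega|g'^{-1}\zeta)_o\ge\beta_\xi(go,g'o)-R-O(\delta).
\]
The second term on the left is bounded because $g'^{-1}\zeta\in A$. The right side tends to infinity with $J$, which proves the claim. The same proof applies to the reflection, since $\beta_\zeta(o,go)=-\beta_\xi(o,go)+O(1)$ for the elements considered.
\end{proof}

\subsection{Patterson densities and Gibbs measures}\label{gibbs}
In the Riemannian setting, assume that $(\Gamma,F)$ is of divergence type. Put $\nu=\nu^F$ and $\check\nu=\nu^{F\circ\iota}$, where $\iota$ is the antipodal map of $T^1X$. We have
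\[
\frac{d\gamma\nu}{d\nu}(\xi)=\lim_{x\to\xi}\exp\Big(\int_{\gamma o}^x(F-\sigma)-\int_o^x(F-\sigma)\Big).
\]
We use the following facts from \cite[Chapters 3 and 5]{PPS}. There is a positive continuous function $k$ on the complement of the diagonal in $Z\times Z$ such that $m=k^2\,\check\nu\otimes\nu$ is $\Gamma$-invariant. The Gibbs measure is the measure induced by $m\otimes dt$ on $\Gamma\backslash T^1X$. By the Hopf--Tsuji--Sullivan--Roblin theorem, divergence implies that $m$ is ergodic and that the geodesic flow is conservative and ergodic. The measures $\nu$ and $\check\nu$ have no atoms and are supported on the limit set $\Lambda$.

\subsection{Random walks}\label{walks}
Let $\mu$ be as in Theorem C. Let $(w_n)_{n\in\mathbb Z}$ be the two-sided walk: $w_0=e$, and the increments $w_{n-1}^{-1}w_n$ are independent with law $\mu$. Then $(w_{-n})_{n\ge0}$ is the walk driven by $\check\mu(g)=\mu(g^{-1})$. By Maher and Tiozzo \cite{MT}, the limits $\xi=\lim w_no$ and $\zeta=\lim w_{-n}o$ as $n\to+\infty$ exist almost surely, and their laws $\nu$ and $\check\nu$ are non-atomic. Shifting the increments by $n$ replaces $z_0=(\zeta,\xi)$ by
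\[
z_n=w_n^{-1}(\zeta,\xi).
\]
So $(z_n)$ is a stationary ergodic sequence with law $\check\nu\otimes\nu$. In particular, $\check\nu\otimes\nu$ is $\Gamma$-ergodic.

Let $\tau(g)$ be the probability that $w_n=g$ for some $n\ge0$. It is proportional to the Green function, so the corresponding probability for $\check\mu$ is $\tau(g^{-1})$. The strong Markov property gives
\begin{equation}\label{harnack}
\nu\ge\tau(g)\,g\nu,\qquad\check\nu\ge\tau(g)\,g^{-1}\check\nu .
\end{equation}
Chawla, Forghani, Frisch and Tiozzo \cite[Theorem 1.2]{CFFT} proved that, under the hypotheses of Theorem C, $(Z,\nu)$ is the Poisson boundary of $\mu$. Their theorem applies to $\check\mu$ as well. Along almost every path, the Martin kernels converge to the Radon--Nikodym derivatives on the Poisson boundary \cite[\S24]{Wo}. Therefore, almost surely,
\begin{equation}\label{martin}
\lim_{n\to+\infty}\frac{\tau(w_{-n}^{-1}h)}{\tau(w_{-n}^{-1})}=\frac{dh\check\nu}{d\check\nu}(\zeta)\qquad\text{for all }h\in\Gamma .
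\end{equation}

\section{The Harish-Chandra function}\label{HC}

In this section and the next, we are in the Riemannian setting and $\Gamma$ is convex cocompact. The constants in $\lesssim$, $\asymp$ and $O(1)$ depend only on $X$, $\Gamma$, $F$ and $o$.

\subsection{Shadows}
Fix $r\ge1$ such that every geodesic from $o$ to a point of $\Gamma o\cup\Lambda$ stays within $r$ of $\Gamma o$. For integers $n\ge0$ put $C_n=\{g:n-r\le|g|\le n+r\}$. For $\xi\in\Lambda$, choose measurably $\xi_j\in C_j$ such that $\xi_jo$ is within $r$ of the point of $[o,\xi)$ at time $j$. Define $\gamma_j$ in the same way, using $[o,\gamma o]$, for $0\le j\le|\gamma|$.

Let $O_R(g)$ be the set of $\xi\in\Lambda$ such that $[o,\xi)$ passes within $R$ of $go$. The diameter of $\Lambda\setminus g^{-1}O_R(g)$ tends to zero as $R\to\infty$, uniformly in $g$. We fix a large $R$, so that this set has $\nu$-measure at most $1/4$, and write $O(g)=O_R(g)$. Shadows of a fixed radius have bounded multiplicity over any annulus of bounded thickness. The shadows $O(g)$ with $g\in C_n$ cover $\Lambda$.

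Call a product $g\cdot h$ \emph{aligned} if $go$ is at bounded distance from $[o,gho]$. The H\"older estimates and Mohsen's shadow lemma \cite[Chapter 3]{PPS} give the following facts, which also hold for $\check p$ and $\check\nu$.
\begin{itemize}
\item[(a)] $p(gh)\asymp p(g)p(h)$ if $g\cdot h$ is aligned.
\item[(b)] $\nu(O_{R'}(g))\asymp p(g)$ for each fixed $R'\ge R$. Hence $\sum_{C_n}p\asymp1$.
\item[(c)] If $\gamma=gh^{-1}$ and $go$ is at bounded distance from the three sides of the triangle $(o,\gamma o,\xi)$, then $\frac{d\gamma\nu}{d\nu}(\xi)\asymp p(h)/p(g)$.
\end{itemize}
For a suitable fixed alignment constant we also have:
\begin{itemize}
\item[(d)] For all $g$ and $n$, the sum of $p(h)$ over the $h\in C_n$ with $g\cdot h$ aligned is $\asymp1$.
\end{itemize}
Indeed, $g\cdot\xi_n$ is aligned for all $\xi\in g^{-1}O(g)$, so the corresponding shadows cover a set of measure at least $3/4$. The same holds for $\check p$ and, by inversion, for products $h\cdot g$.

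\subsection{Estimates}
For $0\le j\le|\gamma|$, write $g=\gamma_j$ and $h=\gamma^{-1}\gamma_j$, and put $I_j(\gamma)=O(g)\cap\gamma O(h)$. Each $\xi\in\Lambda$ lies in some $I_j(\gamma)$, and it can do so only for $j=(\gamma o|\xi)_o+O(1)$. Since $\nu(g^{-1}I_j(\gamma))\ge1/2$, fact (c) gives $\nu(I_j(\gamma))\asymp p(g)$ and then
\begin{equation}\label{piece}
\int_{I_j(\gamma)}\pi(\gamma)\one\,d\nu\asymp\sqrt{p(g)p(h)} .
\end{equation}
Summing over $j$, we obtain
\begin{equation}\label{phi}
\phi(\gamma)\asymp\sum_{0\le j\le|\gamma|}\sqrt{p(\gamma_j)\,p(\gamma^{-1}\gamma_j)} .
\end{equation}
For symmetric $F$ all the terms are comparable, and this is the estimate of \cite{BoMa}. In general the relevant quantity is
\[
\theta_n=\sum_{g\in C_n}\sqrt{p(g)\check p(g)} .
\]

\begin{lemma}\label{dich}
Either $\theta_n\asymp1$, or $\theta_n\lesssim\vartheta^{2n}$ for some $\vartheta\in(0,1)$. If $F$ is not reversible, the second alternative holds.
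\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $\theta_n\lesssim1$. Since shadows are non-empty, an element of length $j+O(1)$ is at bounded distance from $C_j$. So thickening the annulus changes $\theta_j$ by a bounded factor. Cutting $\gamma\in C_{i+j}$ at $\gamma_i$ now gives $\theta_{i+j}\le C\theta_i\theta_j$. Either $C\theta_n\ge1$ for all $n\geq1$, or $\theta_n$ decays exponentially.

The ergodic measures $\nu$ and $\check\nu$ are equivalent or singular. If they are equivalent, then $m$ is proportional to its image under the flip, by ergodicity. Take a loxodromic $b$ and a box about $(b^-,b^+)$. As $n\to+\infty$, with constants depending on $b$,
\[
p(b^n)\asymp m(A\times b^nB)\asymp m(b^nB\times A)\asymp p(b^{-n}).
\]
So $F$ is reversible. If they are singular, choose disjoint compact sets which carry all but $\eps$ of $\nu$ and of $\check\nu$ respectively. For large $n$, each shadow $O(g)$ with $g\in C_n$ misses one of them. By (b) and Cauchy--Schwarz, $\theta_n\lesssim\sqrt\eps$. Hence $\theta_n\to0$.
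\end{proof}

Put $s=1$ in the first case of Lemma \ref{dich} and $s=0$ in the second. The two growth rates below were found for matrix systems on free groups in \cite{KSS2}.

\begin{prop}\label{growth}
For $n\ge1$ we have $\sum_{C_n}\phi^2\lesssim n^{1+s}$ and $\Phi_n\asymp n^{2+s}$.
\end{prop}

\begin{proof}
For $i\le j$ write $\gamma=abc$, where $a=\gamma_i$ and $ab=\gamma_j$. By (a), the product of the terms $i$ and $j$ of \eqref{phi} is comparable to
\begin{equation}\label{abc}
p(a)\sqrt{p(b)\check p(b)}\,\check p(c).
\end{equation}
Its sum over $\gamma\in C_n$ is $\lesssim\theta_{j-i}$. Summing over $i$ and $j$ gives the upper bounds.

For the lower bound, consider all triples $(a,b,c)$ of elements of length at most $n/3$ such that $a\cdot b$ and $(ab)\cdot c$ are aligned. Each triple determines $\gamma=abc$, of length at most $n$, and indices $i\le j$ such that $a$ is near $\gamma_i$ and $ab$ is near $\gamma_j$. Each $(\gamma,i,j)$ arises boundedly often. So $\Phi_n$ dominates the sum of \eqref{abc} over these triples. By (d), this sum is $\gtrsim n^2\sum_{l\le n/3-r}\theta_l\gtrsim n^{2+s}$ for large $n$.
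\end{proof}

\section{Uniform boundedness}\label{UB}

Let $q_n(\gamma)=\sqrt{p(\gamma)}$ for $|\gamma|\le n$ and $q_n(\gamma)=0$ otherwise, and write $\pi(q_n)=\sum q_n(\gamma)\pi(\gamma)$. Property RD gives $\|\pi(q_n)\|\lesssim n^2$. When $s=0$ we need to gain a factor $\sqrt n$. The gain is analogous to the one in the strong Haagerup inequality of Kemp and Speicher \cite{KeSp}.

\begin{lemma}\label{strong}
$\|\pi(q_n)\|\lesssim n^{(3+s)/2}$.
\end{lemma}

\begin{proof}
For operators preserving non-negative functions, write $T\preceq T'$ if $Tu\lesssim T'u$ for all $u\ge0$. This implies $\|T\|\lesssim\|T'\|$. If $c$ is supported on an annulus of bounded thickness, bounded multiplicity gives
\begin{equation}\label{create}
\Big\|\sum_gc(g)\one_{O_{R'}(g)}\pi(g)\Big\|\lesssim\|c\|_{\ell^2}.
\end{equation}
So the operators
\[
V_j=\sum_{g\in C_j}\sqrt{p(g)}\,\one_{O(g)}\pi(g),\qquad W_j=\sum_{g\in C_j}\sqrt{\check p(g)}\,\one_{O(g)}\pi(g)
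\]
are uniformly bounded. Put $V=\sum_{j\le n}V_j$ and $W=\sum_{j\le n}W_j$. In the notation of \eqref{piece},
\[
\one_{I_j(\gamma)}\pi(\gamma)=\one_{O(g)}\pi(g)\pi(h)^*\one_{O(h)},\qquad p(\gamma)\asymp p(g)\check p(h).
\]
Hence $\pi(q_n)\preceq VW^*$. This settles the case $s=1$.

Let $s=0$. Put $P_l=\{\xi\in\Lambda:\check p(\xi_l)\le p(\xi_l)\}$ and $Q_l=\Lambda\setminus P_l$. We claim that for $d\ge l$,
\begin{equation}\label{orth}
\|\one_{P_l}W_i^*W_{i+d}\|\lesssim\vartheta^l,\qquad\|\one_{Q_l}V_i^*V_{i+d}\|\lesssim\vartheta^l .
\end{equation}
Suppose that $g\in C_i$ and $gh\in C_{i+d}$ have intersecting shadows. Then $g\cdot h$ is aligned, $|h|=d+O(1)$, and $g^{-1}(O(g)\cap O(gh))\subset O_{R'}(h)$ for a fixed $R'$. Using (a), and summing over $g$ by (b), we get
\[
\one_{P_l}W_i^*W_{i+d}\preceq\sum_{|h|=d+O(1)}\sqrt{\check p(h)}\,\one_{P_l\cap O_{R'}(h)}\pi(h).
\]
If $\xi\in P_l\cap O_{R'}(h)$, then $h$ is an aligned product $\xi_l\cdot h'$ with $|h'|=d-l+O(1)$. So the sum of $\check p(h)$ over the non-zero terms is at most a constant times
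\[
\sum_{g\in C_l,\ \check p(g)\le p(g)}\check p(g)\le\theta_l .
\]
Now \eqref{create} gives the first inequality of \eqref{orth}. The second follows by exchanging $p$ and $\check p$.

Put $L=\lfloor n^{1/4}\rfloor$. Partition $P_L$ into sets $Y_0,\dots,Y_L$, where $\xi\in Y_l$ if $l$ is the least index with $\xi\in P_l\cap\dots\cap P_L$. Then $Y_l\subset P_{\min(d,L)}$ for $d\ge l$, and $Y_l\subset Q_{l-1}$ for $l\ge1$. Expanding $\one_{Y_l}W^*W\one_{Y_l}$ and $\one_{Y_l}V^*V\one_{Y_l}$ and using \eqref{orth}, we find
\[
\|W\one_{Y_l}\|^2\lesssim n(l+1+n\vartheta^L)\lesssim n(l+1),\qquad\|V\one_{Y_l}\|^2\lesssim nl+n^2\vartheta^l .
\]
Therefore
\[
\|V\one_{P_L}W^*\|\lesssim\sum_{l\le L}\Big(n(l+1)+n^{3/2}\sqrt{l+1}\,\vartheta^{l/2}\Big)\lesssim n^{3/2}.
\]
The same argument, with the roles of $V$ and $W$ exchanged, bounds $V\one_{Q_L}W^*$.
\end{proof}

\begin{prop}\label{bounded}
$\sup_n\|\mathcal N^n\|<\infty$.
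\end{prop}

\begin{proof}
Let $|\gamma|\le n\le l\le2n$, with $n\ge r$. For $w\in C_l$, thinness of triangles gives $\gamma^{-1}O(w)\subset O_{R'}(\gamma^{-1}w)$ for a fixed $R'$. Applying Cauchy--Schwarz on each shadow,
\[
\phi(\gamma)\le\sum_{w\in C_l}\sqrt{\nu(O(w))\,\nu(\gamma^{-1}O(w))}\lesssim\sum_{w\in C_l}\sqrt{p(w)p(\gamma^{-1}w)} .
\]
Summing over $l$ gives $n\phi(\gamma)\lesssim\sum_wq_{4n}(w)q_{4n}(\gamma^{-1}w)$. Thus
\[
n\,\Phi_n\,\mathcal N^n(\one)\preceq\pi(q_{4n})\pi(q_{4n})^* .
\]
Lemma \ref{strong} and Proposition \ref{growth} now bound $\|\mathcal N^n(\one)\|$. Finally, $|\mathcal N^n(f)u|\le\|f\|_\infty\,\mathcal N^n(\one)|u|$.
\end{proof}

\begin{prop}\label{unbounded}
If $s=0$, then $\sup_n\|\mathcal M^n(\one)\|=\infty$.
\end{prop}

\begin{proof}
The operator $T_n=\sum_{C_n}p(\gamma)\pi(\gamma)/\phi(\gamma)$ is dominated by a sum of boundedly many $\mathcal M^l(\one)$. We show that $\|T_n^*\one\|^2\gtrsim n$. For $j\le n-r$ and $g\in C_j$, put
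\[
y_{j,g}=\sum_{\gamma\in C_n,\ \gamma_j=g}\frac{\check p(\gamma)}{\phi(\gamma)}\one_{I_j(\gamma)}\pi(\gamma)\one,\qquad
t_{j,g}=\sum_{\gamma\in C_n,\ \gamma_j=g}\frac{\check p(\gamma)^{3/2}}{\phi(\gamma)} .
\]
The functions $y_{j,g}$ are non-negative and their sum is $\lesssim T_n^*\one$. Hence $\|T_n^*\one\|^2\gtrsim\sum\|y_{j,g}\|^2$. By \eqref{piece} and the relation $\check p(\gamma)\asymp\check p(g)p(h)$, the integral of $y_{j,g}$ is comparable to $t_{j,g}\sqrt{p(g)/\check p(g)}$. As $y_{j,g}$ is supported in $O(g)$, two applications of Cauchy--Schwarz give
\[
\sum_{g\in C_j}\|y_{j,g}\|^2\gtrsim\sum_{g\in C_j}\frac{t_{j,g}^2}{\check p(g)}\gtrsim\Big(\sum_{C_n}\frac{\check p^{3/2}}\phi\Big)^2 .
\]
By \eqref{phi}, $\sum_{C_n}\check p^{1/2}\phi\lesssim\sum_j\theta_j\lesssim1$. Since $\sum_{C_n}\check p\asymp1$, Cauchy--Schwarz gives $\sum_{C_n}\check p^{3/2}/\phi\gtrsim1$. Summing over $j$ completes the proof.
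\end{proof}

\section{Analysis of intertwiners}\label{inter}

In this section $Z$ may be any complete separable metric space on which a countable group $\Gamma$ acts by homeomorphisms. Boxes, the sets $S_\eps$ and rigidity are defined as before.

\begin{theorem}\label{criterion}
Let $\nu$ and $\check\nu$ be non-atomic quasi-invariant probability measures on $Z$. Suppose that $m=k^2\,\check\nu\otimes\nu$ is invariant and ergodic, where $0<k<\infty$ almost everywhere. Suppose that some box $(A,B)$ with $\nu(B)>0$ satisfies the following conditions.
\begin{itemize}
\item[(H1)] $\int_Bk(\zeta,\xi)^2\,d\nu(\xi)<\infty$ for all $\zeta$ in a subset of $A$ of positive $\check\nu$-measure.
\item[(H2)] For every compact $D\subset A\times B$ with $0<m(D)<\infty$ there is $c>0$ such that, for every $\eps>0$, some function $a:S_\eps\to[0,\infty)$ satisfies
\[
\sum_ga(g)\one_{gB}\le1,\qquad\sum_ga(g)\one_{g^{-1}A}\le1,\qquad\sum_ga(g)\,m(D\cap gD)\ge c .
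\]
The first two inequalities are required at every point of $Z$.
\end{itemize}
Then $\nu$ is rigid.
\end{theorem}

We assume these hypotheses for the rest of the section. The measures $\nu$ and $\check\nu$ are ergodic. For $x\ge0$ put
\[
Kx(\zeta)=\int k(\zeta,\xi)x(\xi)\,d\nu(\xi)\in[0,\infty].
\]
The invariance of $m$ gives $K\pi(g)x=\pi_{\check\nu}(g)Kx$.

\subsection{Reduction to one box}

\begin{lemma}\label{exhaust}
Let $Y\subset Z$ be closed, and let $A_1\subset A$ have positive $\check\nu$-measure.
\begin{enumerate}
\item The sets $gB$ with $Y\subset gA$ cover $\nu$-almost all of $Z\setminus Y$.
\item The sets $gA_1$ with $Y\subset gB$ cover $\check\nu$-almost all of $Z\setminus Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact $D\subset A_1\times B$ with $0<m(D)<\infty$. In (H2) we have $\sum a(g)\one_{gD}\le1$, so $D\cap\bigcup_{g\in S_\eps}gD$ has measure at least $c$. These sets decrease as $\eps\to0$, so their intersection has positive measure. If $(\zeta,\xi)$ lies in it, then for each $\eps$ there is $g$ such that $\xi\in gB\subset Z\setminus gA$ and $\diam(Z\setminus gA)\le\eps$.

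Such a point $\xi$ has the following property: for every closed $Y\not\ni\xi$ there is $g$ with $\xi\in gB$ and $Y\subset gA$. This property is Borel and $\Gamma$-invariant, so it holds almost everywhere. This proves (1). The same argument with $g^{-1}D$ in place of $gD$ proves (2).
\end{proof}

\begin{lemma}\label{onebox}
If $T$ is a bounded intertwiner from $\pi$ to a covariant pair $(\rho,E)$ and $E(A)T\one_B=0$, then $T$ is local.
\end{lemma}

\begin{proof}
By covariance, $E(gA)T\one_{gB}=0$ for all $g$. Lemma \ref{exhaust}(1) gives $E(Y)T\one_{Z\setminus Y}=0$ for closed $Y$. Inner regularity extends this to all Borel sets. Applying it to $U$ and to $Z\setminus U$, we obtain $E(U)T=E(U)T\one_U=T\one_U$.
\end{proof}

\subsection{Step 1: a lower bound off the diagonal}

\begin{prop}\label{dominate}
Let $T$ be a bounded intertwiner from $\pi$ to a covariant pair $(\rho,E)$, and suppose that $T$ is not local. There is $\kappa>0$ such that
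\begin{equation}\label{dom}
\|E(U)Tx\|\ge\kappa\,\|\one_{U\setminus Y}Kx\|_{L^2(\check\nu)}
\end{equation}
for all Borel sets $U$, all closed sets $Y$, and all $x\ge0$ in $L^2(\nu)$ which vanish off $Y$.
\end{prop}

\begin{proof}
By Lemma \ref{onebox} there is a unit vector $v$ in the range of $E(A)$ with $\one_BT^*v\ne0$. By (H1) there are $M$ and a compact set $A_0\subset A$ of positive measure on which $\int_Bk^2\,d\nu\le M$. The function $h(\xi)=\int_{A_0}k(\zeta,\xi)^2\,d\check\nu(\zeta)$ is positive and integrable on $B$. On $B$ we write
\[
T^*v=f\sqrt h,\qquad 0\ne f\in L^2(B,h\nu).
\]
Choose $t>0$ and a compact set $B_0\subset B$ of positive measure on which $|f|\ge2t$. Apply (H2) to $D=A_0\times B_0$ with $\eps=1/n$, and call the resulting weights $a_n$.

For $g\in S$ let $f_g$ be the mean of $f$ on $gB$ for the measure $h\nu$, and put $e_g^2=\int_{gB}|f-f_g|^2h\,d\nu$. Then
\begin{equation}\label{error}
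\sum_ga_n(g)e_g^2\longrightarrow0 .
\end{equation}
Indeed, the square root of this sum is a seminorm in $f$, bounded by $\|f\|_{L^2(B,h\nu)}$ because $\sum a_n(g)\one_{gB}\le1$. It tends to zero on the dense subspace of bounded Lipschitz functions, because $\diam gB\le1/n$.

Let $x\ge0$ belong to $L^2(B,\nu)$, and let $g\in S$. The vector $\rho(g^{-1})v$ lies in the range of $E(g^{-1}A)$, so
\[
|\langle\pi(g)x,T^*v\rangle|=|\langle Tx,\rho(g^{-1})v\rangle|\le\|E(g^{-1}A)Tx\| .
\]
The function $\pi(g)x$ vanishes off $gB$, so
\[
|\langle\pi(g)x,T^*v\rangle|\ge|f_g|\int\pi(g)x\,\sqrt h\,d\nu-e_g\|x\| .
\]
The invariance of $m$ and Minkowski's integral inequality give
\[
\int\pi(g)x\,\sqrt h\,d\nu=\int x(\xi)\Big(\int_{g^{-1}A_0}k(\zeta,\xi)^2\,d\check\nu(\zeta)\Big)^{1/2}d\nu(\xi)\ge\|\one_{g^{-1}A_0}Kx\| .
\]
Together, these three relations yield
\begin{equation}\label{key}
|f_g|\,\|\one_{g^{-1}A_0}Kx\|\le\|E(g^{-1}A)Tx\|+e_g\|x\| .
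\end{equation}

We now average \eqref{key}. Put
\[
\psi_n=\sum_{|f_g|\ge t}a_n(g)\one_{A_0\cap g^{-1}A_0}\le1 .
\]
If $|f_g|<t$, then $m(D\cap gD)\le\int_{B_0\cap gB}h\,d\nu\le e_g^2/t^2$. For every $g$ we also have
\[
m(D\cap gD)=m(D\cap g^{-1}D)\le M\check\nu(A_0\cap g^{-1}A_0).
\]
So (H2) and \eqref{error} give $\liminf\int\psi_n\,d\check\nu\ge c/M$. Along a subsequence, $\psi_n$ converges weak* in $L^\infty(\check\nu)$ to a non-zero function $\psi\ge0$, which does not depend on $x$.

Let $U$ be closed, and let $U_n$ be its closed $1/n$-neighbourhood. Square \eqref{key}, multiply by $a_n(g)$, and sum over the $g$ such that $|f_g|\ge t$ and $g^{-1}A$ meets $U$. Since $\sum a_n(g)\one_{g^{-1}A}\le1$, we get
\[
t^2\int_U\psi_n(Kx)^2\,d\check\nu\le2\|E(U_n)Tx\|^2+2\|x\|^2\sum_ga_n(g)e_g^2 .
\]
The function $Kx$ is bounded on $A_0$, so in the limit $t^2\int_U\psi(Kx)^2d\check\nu\le2\|E(U)Tx\|^2$. By regularity this holds for all Borel $U$.

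Hence there are $\kappa>0$ and a set $A_1\subset A_0$ of positive measure such that
\begin{equation}\label{translate}
\|E(U)Tx\|\ge\kappa\,\|\one_{U\cap gA_1}Kx\|\qquad\text{for all Borel $U$ and all $0\le x\in L^2(gB,\nu)$},
\end{equation}
first for $g=e$ and then, by covariance, for every $g\in\Gamma$. By Lemma \ref{exhaust}(2), almost all of $U\setminus Y$ is a countable disjoint union of Borel pieces, each contained in some $gA_1$ with $Y\subset gB$. Applying \eqref{translate} to each piece and adding the squares gives \eqref{dom}.
\end{proof}

\subsection{Step 2: positivity}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that some intertwiner $T$ is not local. We first show that $K$ is bounded. By \eqref{dom},
\[
\|\one_{Z\setminus Y}K(\one_Yx)\|\le\kappa^{-1}\|T\|\,\|x\|\qquad(x\ge0)
\]
for closed $Y$. By inner regularity and monotone convergence, this holds for all Borel $Y$. Take a countable Borel partition of $Z$ of mesh at most $\eps$, and let $Y$ be the union of a random family of its pieces, each chosen independently with probability $1/2$. If $d(\zeta,\xi)>\eps$, then with probability $1/4$ we have $\zeta\notin Y$ and $\xi\in Y$. Taking expectations shows that the kernel $k\one_{\{d>\eps\}}$ defines an operator of norm at most $4\|T\|/\kappa$. The diagonal is null, so letting $\eps\to0$ shows that $K:L^2(\nu)\to L^2(\check\nu)$ is bounded.

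The operator $K^*K$ commutes with $\pi$ and has a strictly positive integrable kernel $k_2$. As $\nu$ is not a Dirac mass, $K^*K$ is not local for the pair formed by $\pi$ and the multiplication operators. The ergodic measures $\nu$ and $\check\nu$ are either singular or equivalent.

Suppose that they are singular. Apply Proposition \ref{dominate} to $K^*K$, with $\nu(U)=0$, $\check\nu(U)=1$, $Y=\overline B$ and $x=\one_B$. The left side of \eqref{dom} is zero and the right side is positive. This is a contradiction.

Suppose that they are equivalent. After changing $k$ we may assume that $\check\nu=\nu$, and $K$ remains bounded. The function $k_2/k$ is $\Gamma$-invariant, hence equal to a constant $c_0>0$. Thus $K^*K=c_0K$, and $P=K/c_0$ is a non-zero orthogonal projection with strictly positive kernel. If $u\neq0$ is real and $Pu=u$, then $|u|\le P|u|$ and $\|P|u|\|\le\|u\|$. So $|Pu|=P|u|$, and $u$ is strictly positive or strictly negative. Two such functions cannot be orthogonal, so the range of $P$ is spanned by one positive unit vector $u$.

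The operators $\pi(g)$ preserve this range and preserve positivity, so they fix $u$. Then $u^2\nu$ is an invariant non-atomic probability measure. It gives the same positive mass to all the sets $gB$, which by (H2) include sets of arbitrarily small diameter. This is impossible.
\end{proof}

\section{Recurrence}\label{rec}

To verify (H2), we look for families $\cF_N\subset S_\eps$ such that the sets $gB$ have multiplicity $O(N)$, the sets $g^{-1}A$ have multiplicity $O(N)$, and $\sum_{g\in\cF_N}m(D\cap gD)$ is at least of order $N$.

\subsection{Patterson densities}

\begin{prop}\label{recGibbs}
If $(\Gamma,F)$ is of divergence type, then the measures of Subsection \ref{gibbs} satisfy the hypotheses of Theorem \ref{criterion}, for every box with $m(A\times B)>0$.
\end{prop}

\begin{proof}
Condition (H1) holds because $k$ is bounded on $A\times B$. Choose $R$ such that every geodesic from $A$ to $B$ passes within $R$ of $o$. We measure length by counting orbit points:
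\[
\ell(g)=\#\{h\in\Gamma:d(ho,[o,go])\le2R\}=\ell(g^{-1}),\qquad\cF_N=\{g\in S_\eps:\ell(g)\le N\}.
\]
Fix $\zeta\in A$ and $\xi\in B$. If $g\in\cF_N$ and $\xi\in gB$, then by \eqref{cross} the geodesic $(\zeta,\xi)$ passes within $R$ of $o$ and of $go$. Take finitely many such elements whose projections to the geodesic lie on one side of the projection of $o$, and let $g$ be the one which projects farthest. By convexity, all of them are counted by $\ell(g)$. So the sets $gB$ with $g\in\cF_N$ have multiplicity at most $2N$. By reflection, so do the sets $g^{-1}A$.

Let $D$ be as in (H2), and let $\widehat D$ be the compact set of geodesics passing within $3R$ of $o$. For $z=(\zeta,\xi)$ put
\[
n_D(z,t)=\#\{g:z\in gD,\ 0\le\beta_\xi(o,go)\le t\},
\]
and define $n_{\widehat D}$ in the same way. By discreteness, each unit interval of values of $\beta_\xi(o,go)$ contributes a bounded number of elements. Parametrize the geodesic $z$ by $\beta_\xi(o,\cdot)$. Up to a bounded error, $n_D(z,t)$ is the integral, along the flow from time $0$ to time $t$, of the $\Gamma$-periodization of $\one_{D\times[0,1]}$. The flow is conservative and ergodic. By Hopf's ratio ergodic theorem, for almost every $z$ both counts tend to infinity and
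\[
n_D(z,t)/n_{\widehat D}(z,t)\longrightarrow c_1:=m(D)/m(\widehat D)>0 .
\]

If $z\in D\cap gD$ and $0\le\beta_\xi(o,go)\le t$, then $[o,go]$ lies within $R$ of $z$, and so $\ell(g)\le n_{\widehat D}(z,t)+O(1)$. Together with Lemma \ref{contract}, this gives, for almost every $z\in D$,
\[
\liminf_{N\to\infty}\frac1N\#\{g\in\cF_N:z\in gD\}\ge c_1 .
\]
By Fatou's lemma, $a=\one_{\cF_N}/(2N)$ satisfies (H2) for large $N$, with $c=c_1m(D)/4$.
\end{proof}

\subsection{Random walks}
Without a moment condition, $N$ steps of the walk may produce a geodesic segment which crosses far more than $N$ translates of the box. We keep only the crossings at which the harmonic measure splits in a balanced way. Each of them uses up a definite amount of entropy, so there are only $O(N)$ of them.

We use the notation of Subsection \ref{walks} and the box of Lemma \ref{chains}. The supports of $\nu$ and $\check\nu$ are closed, invariant and infinite, so they contain $b^\pm$. Choose two points of $B\cap\operatorname{supp}\nu$. Let $B_1',B_2'$ be the $\eta$-balls and $B_1,B_2$ the $2\eta$-balls about them. We take $\eta\le d(A,B)/3$ so small that $B_1,B_2\subset B$ and $d(B_1,B_2)>\eta$. For $0<\alpha<1/2$, call $g\in S$ \emph{balanced} if
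\[
\nu(gB_i)\ge\alpha\,\nu(g\widehat B)\qquad(i=1,2),
\]
and if the reflected conditions hold for $g^{-1}$, $\check\nu$ and similarly chosen subsets of $A$. Put
\[
\cG_N=\{g\in S:\tau(g)\ge e^{-(H(\mu)+1)N}\},\qquad\cF_N=\{g\in\cG_N:g\text{ is balanced}\}.
\]

\begin{lemma}\label{count}
There is $C$, independent of $N\geq1$ and $\alpha$, such that
\[
\sum_{g\in\cF_N}\one_{gB}\le\frac{CN}\alpha,\qquad\sum_{g\in\cF_N}\one_{g^{-1}A}\le\frac{CN}\alpha,\qquad\sum_{g\in\cG_N\setminus\cF_N}\tau(g)\le C+\frac{CN}{\log(1/\alpha)} .
\]
\end{lemma}

\begin{proof}
By \eqref{harnack}, $\nu(g\widehat B)\ge\tau(g)\nu(B)\ge e^{-C_1N}$ for $g\in\cG_N$, with a fixed $C_1$. Fix $\xi$, and let $g$ precede $g'$ in one of the sequences of Lemma \ref{chains}. The set $g^{-1}g'\widehat B$ has diameter less than $\eta$ and contains the point $g^{-1}\xi$ of $B$. It therefore lies in $\widehat B$ and misses $B_1$ or $B_2$.

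If $g$ is balanced, it follows that $\nu(g'\widehat B)\le(1-\alpha)\nu(g\widehat B)$. A sequence of elements of $\cF_N$ thus has length at most $1+C_1N/\alpha$. This proves the first bound, and reflection proves the second.

Now consider the set $\mathcal U_i$ of those $g\in\cG_N$ with $\nu(gB_i)<\alpha\nu(g\widehat B)$. If $g\in\mathcal U_i$ and $\xi\in gB_i'$, then $g'\widehat B\subset gB_i$, so $\nu(g'\widehat B)<\alpha\nu(g\widehat B)$. Hence the sets $gB_i'$ with $g\in\mathcal U_i$ have multiplicity at most $J(1+C_1N/\log(1/\alpha))$. Integrate against $\nu$ and use $\nu(gB_i')\ge\tau(g)\nu(B_i')$. This bounds $\sum_{\mathcal U_i}\tau$. The reflected conditions are treated in the same way.
\end{proof}

\begin{prop}\label{recWalk}
Under the hypotheses of Theorem C, the measures $\nu$ and $\check\nu$ satisfy the hypotheses of Theorem \ref{criterion}, with
\[
k(\zeta,\xi)^2=\sup_{h\in\Gamma}\ \frac{dh\check\nu}{d\check\nu}(\zeta)\,\frac{dh\nu}{d\nu}(\xi).
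\]
\end{prop}

\begin{proof}
The measure $m=k^2\,\check\nu\otimes\nu$ is the supremum of the translates of $\check\nu\otimes\nu$. So it is invariant, and $k\ge1$. We shall prove that $k<\infty$ together with (H1).

\emph{Counting returns.} Let $D\subset A\times B$ be compact, with $c_D=(\check\nu\otimes\nu)(D)>0$. Let $q>0$ be the probability that the walk never returns to $e$. Given a return, $\xi$ has law $\nu$, by the strong Markov property. So $\xi$ is independent of the event of returning. Consequently the stationary events
\[
\{z_n\in D\text{ and }w_j\ne w_n\text{ for all }j>n\}
\]
have probability $qc_D$. By Birkhoff's theorem, the set $\mathcal R_N=\{w_n:1\le n\le N,\ z_n\in D\}$ almost surely has at least $(qc_D-o(1))N$ elements.

Suppose that $z_0\in D$. Since $w_no\to\xi\ne\zeta$, we have $\beta_\zeta(o,w_no)\to-\infty$. By \eqref{change}, $\beta_\xi(o,w_no)\to+\infty$ along the times at which $z_n\in D$. By Lemma \ref{contract}, $w_n\in S_\eps$ at all but finitely many of these times. Moreover $\tau(w_n)\ge\prod_{j=1}^n\mu(w_{j-1}^{-1}w_j)$. As the entropy is finite, the law of large numbers gives $\mathcal R_N\cap S\subset\cG_N$ for large $N$. By Fatou's lemma,
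\[
\mathbb E\big[\one_{\{z_0\in D\}}\,\#(\mathcal R_N\cap\cG_N\cap S_\eps)\big]\ge(qc_D^2-o(1))N .
\]
The expected number of elements of $\cG_N\setminus\cF_N$ visited by the walk is the third sum in Lemma \ref{count}. We may therefore fix $\alpha$, depending on $D$ but not on $\eps$, such that for all large $N$
\begin{equation}\label{returns}
\mathbb E\big[\one_{\{z_0\in D\}}\,\#(\mathcal R_N\cap\cF_N\cap S_\eps)\big]\ge c_2N,\qquad c_2=qc_D^2/2 .
\end{equation}

\emph{Proof of (H2).} If $g\in\mathcal R_N$, then $z_0\in gD$. Since $m\ge\check\nu\otimes\nu$, inequality \eqref{returns} gives $\sum_{g\in\cF_N\cap S_\eps}m(D\cap gD)\ge c_2N$. By Lemma \ref{count}, we can take $a=\frac\alpha{CN}\one_{\cF_N\cap S_\eps}$ and $c=c_2\alpha/C$.

\emph{Proof of (H1).} Fix one set $D$ as above. Lemma \ref{count} gives $\sum_{\cF_N}\nu(gB)\le CN/\alpha$. So the sum of $\tau(g)$ over the $g\in\cF_N$ with $\nu(gB)>M\tau(g)$ is at most $CN/(\alpha M)$. Choose $M$ so that this is at most $c_2N/2$. By \eqref{returns}, for large $N$,
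\[
\sum_{n=1}^N\PP\big(z_n\in D,\ \nu(w_nB)\le M\tau(w_n)\big)\ge c_2N/2 .
\]
The pair $(w_n,z_n)$ has the same law as $(g_n,z_0)$, where $g_n=w_{-n}^{-1}$. Hence, with positive probability, $z_0\in D$ and $\nu(g_nB)\le M\tau(g_n)$ for infinitely many $n$.

By \eqref{harnack}, $g_n^{-1}\nu\ge\tau(g_nh)\,h\nu$ for every $h\in\Gamma$. For these values of $n$ it follows that
\[
\int_B\sup_h\frac{\tau(g_nh)}{\tau(g_n)}\frac{dh\nu}{d\nu}\,d\nu\le\frac{\nu(g_nB)}{\tau(g_n)}\le M .
\]
By \eqref{martin} and Fatou's lemma, $\int_Bk(\zeta,\cdot)^2\,d\nu\le M$ for a set of $\zeta\in A$ of positive measure. This is (H1). Finally, the invariant set $\{k<\infty\}$ has positive measure, so it is conull.
\end{proof}

\section{Conclusion}\label{concl}

\subsection{Proofs}

\begin{proof}[Proof of Theorems B and C]
Rigidity follows from Theorem \ref{criterion} and Propositions \ref{recGibbs} and \ref{recWalk}. An operator which commutes with $\pi$ is therefore local, so it commutes with $L^\infty(\nu)$. It is then multiplication by a $\Gamma$-invariant function, which is constant by ergodicity. Thus $\pi$ is irreducible.

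A countable acylindrically hyperbolic group has a non-elementary acylindrical action on a hyperbolic Cayley graph, and the loxodromic elements of this action are WPD \cite{Os}. By \cite{CFFT}, $(\partial X,\nu)$ is the Poisson boundary. This gives the last assertion of Theorem C.
\end{proof}

\begin{proof}[Proof of Corollary D]
A unitary intertwiner from $\pi_\nu$ to $\pi_{\nu'}$ is local, so the two measures have the same null sets. Conversely, if the measures are equivalent, multiplication by $(d\nu/d\nu')^{1/2}$ is a unitary intertwiner.

A positive unital map $\Psi$ on $C(\partial X)$ has a minimal Stinespring dilation $\Psi(f)=T^*(\int f\,dE)T$, where $T$ is an isometry. If $\Psi$ is equivariant, the uniqueness of the minimal dilation provides a representation $\rho$ such that $(\rho,E)$ is covariant and $T$ is an intertwiner. As $T$ is local, $\Psi(f)=T^*Tf=f$.
\end{proof}

To identify the limit in Theorem A, we combine the asymptotic invariance of the weights with Schur's lemma. This idea is due to Kazhdan and Yom Din \cite{KY}.

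\begin{proof}[Proof of Theorem A]
The uniform bound is Proposition \ref{bounded}. The assertion about $\mathcal M^n$ follows from Lemma \ref{dich}, Proposition \ref{unbounded} and the uniform boundedness principle. It remains to compute the limit. By the uniform bound, it suffices to do so for $u,v$ in the dense invariant subspace $L^\infty(\nu)$.

We use the following form of Schur's lemma: an invariant sesquilinear form on $L^\infty(\nu)$ which is separately $L^2$-continuous is a multiple of the inner product. Indeed, such a form is given by a densely defined operator with densely defined adjoint. The closure of this operator has a $(\pi\oplus\pi)$-invariant graph. By Theorem B, the projection onto this graph is a $2\times2$ matrix of scalars, so the operator is scalar.

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. For $u,v,u',v'\in L^\infty(\nu)$ put
\[
\Omega_f(u,v;u',v')=\lim_{n\to\omega}\frac1{\Phi_n}\sum_{|\gamma|\le n}f(\gamma o)\langle\pi(\gamma)u,v\rangle\overline{\langle\pi(\gamma)u',v'\rangle} .
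\]
Since $|\langle\pi(\gamma)u',v'\rangle|\le\|u'\|_\infty\|v'\|_\infty\phi(\gamma)$, Proposition \ref{bounded} gives
\[
|\Omega_f(u,v;u',v')|\lesssim\|f\|_\infty\|u\|_2\|v\|_2\|u'\|_\infty\|v'\|_\infty .
\]
The same bound holds with the two pairs exchanged. So $\Omega_f$ is separately $L^2$-continuous in its four variables.

By Proposition \ref{growth}, finite sets and annuli $|\gamma|=n+O(1)$ do not contribute to the limit. Also, for fixed $g$, the difference $f(\gamma go)-f(\gamma o)$ tends to zero as $|\gamma|\to\infty$. Translating $\gamma$ on the right and on the left therefore gives
\begin{align*}
\Omega_f(\pi(g)u,v;\pi(g)u',v')&=\Omega_f(u,v;u',v'),\\
\Omega_f(u,\pi(g)v;u',\pi(g)v')&=\Omega_{f\circ g}(u,v;u',v').
\end{align*}
Since $\Omega_{\one}(\one,\one;\one,\one)=1$, Schur's lemma yields
\[
\Omega_f(u,v;u',v')=\langle u,u'\rangle\,\Omega_f(\one,v;\one,v'),\qquad\Omega_{\one}(\one,v;\one,v')=\langle v',v\rangle .
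\]
For $0\le f\le1$ we get $0\le\Omega_f(\one,v;\one,v)\le\|v\|_2^2$. So $\Omega_f(\one,v;\one,v')=\langle\Psi(f)v',v\rangle$ for a positive unital equivariant map $\Psi$. Since finite sets do not contribute, $\Psi(f)$ depends only on $f|_{\partial X}$. By Corollary D, $\Psi(f)$ is multiplication by $f$. Hence
\[
\lim_{n\to\omega}\langle\mathcal N^n(f)u,v\rangle=\Omega_f(u,v;\one,\one)=\langle u,\one\rangle\langle f,v\rangle .
\]
The right side does not depend on $\omega$, so the sequence converges.
\end{proof}

\subsection{The divergence hypothesis}

\begin{remark}\label{sharp}
Theorem B is false for ergodic Patterson densities in general, even when $F=0$. Let $\Gamma$ be the commutator subgroup of the fundamental group of a closed hyperbolic surface of genus $4$. By Pollicott and Sharp \cite{PS}, $\#\{\gamma\in\Gamma:|\gamma|\le n\}\asymp e^nn^{-4}$. So the critical exponent is $1$, and the visual measures on the circle form a Patterson density of this dimension. They are ergodic, because an abelian cover of a compact manifold carries no non-constant bounded harmonic function \cite{LS}.

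However, the classical bound $\phi(\gamma)\lesssim(1+|\gamma|)e^{-|\gamma|/2}$ gives $\sum_\Gamma\phi^2\lesssim\sum n^{-2}<\infty$. A square summable positive definite function is a coefficient of the regular representation. So the cyclic subrepresentation generated by $\one$ embeds in $\ell^2(\Gamma)$. The regular representation of an infinite discrete group has no irreducible subrepresentation, and hence $\pi$ is reducible.
\end{remark}

\end{document}
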